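\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\DeclareMathOperator{\bc}{bc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\co}{co}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\hX}{\widehat X}

\begin{document}

\title{The Radon-Nikod\'ym property in subspaces with a basis}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{46B22, 46B15, 46B20. Key words: Radon-Nikod\'ym property,
Schauder basis, convex combinations of slices, octahedral norms}

\begin{abstract}
We prove that a Banach space has the Radon-Nikod\'ym property as soon
as all its subspaces with a Schauder basis have it. This answers a
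question which goes back to Bourgain's 1980 theorem on
finite-dimensional decompositions. We also prove that strong regularity
and the convex point of continuity property are determined by subspaces
with a basis, and that every space with the Daugavet property has a
subspace with a basis and the Daugavet property.
\end{abstract}

\maketitle

\section{Introduction.}

A Banach space has the Radon-Nikod\'ym property (RNP) if, and only if,
each of its nonempty bounded convex subsets has slices of arbitrarily
small diameter. Asking instead for small relatively weakly open subsets
gives the convex point of continuity property (CPCP). Asking for small
convex combinations of slices gives strong regularity. The RNP implies
the CPCP, and the CPCP implies strong regularity \cite{GGMS}. At the
opposite end lies the strong diameter two property (SD2P), which requires
all convex combinations of slices of the unit ball to have diameter $2$.
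Becerra Guerrero, L\'opez-P\'erez and Rueda Zoca showed that the SD2P is
equivalent to octahedrality of the dual norm \cite{BLR1}. By studying
octahedral norms in spaces of operators they proved that it is stable
under projective tensor products \cite{BLR2}.

Such results produce spaces which fail the RNP, and it is natural to ask
in how simple a subspace the failure can already be seen. The RNP is
separably determined \cite{DU}. Bourgain \cite{B} proved much more:
\begin{quote}
\emph{every Banach space failing the RNP has a closed subspace with a
finite-dimensional Schauder decomposition (FDD) which fails the RNP.}
\end{quote}
To the best of our knowledge, it has remained open since then whether the
FDD can be replaced by a basis. The difference is a real one, since
Szarek \cite{Sz} constructed a space with an FDD and no basis.
L\'opez-P\'erez and Soler Arias obtained positive answers for the point
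of continuity property and for the CPCP in spaces not containing $\ell_1$
\cite{LS1,LS2}. We also recall a result attributed to A.~Wessel, that a
space which is not strongly regular has a subspace with a basis failing
the RNP. We have not been able to consult it, and we do not use it.

The aim of this paper is to solve the problem. We prove that every Banach
space failing the RNP has a subspace with a basis which fails the RNP
(Theorem \ref{rnp}). On the way we prove the same statement for strong
regularity and for the CPCP, with no restriction on the space (Theorem
\ref{regular}). The method also has an isometric consequence. Every space
with the Daugavet property contains a subspace with a basis and the
Daugavet property, hence with the SD2P and an octahedral norm (Theorem
\ref{daugavet}).

The difficulty is that the blocks of an FDD may have arbitrarily bad
bases. Pe\l czy\'nski \cite{Pe} and Johnson, Rosenthal and Zippin
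\cite{JRZ} overcame this by adding a suitable summand, but we have to stay
inside the given space. Our main observation is that a large displacement
made of many small steps, taken in successive blocks, lies close to a
subspace with a good basis, provided that the space contains $\ell_1^n$'s
uniformly. The rest is a dichotomy. Either averages of small steps remain
large, and this observation applies, or they become small, and then we can
work with blocks which already have good bases. Treating the strongly
regular case separately, by means of small convex combinations of slices,
is an idea taken from Bourgain's work.

We now fix the notation. Banach spaces are real, and $B_X$, $S_X$ and
$X^*$ denote the unit ball, the unit sphere and the dual of $X$. Every
nonempty relatively weakly open subset of a bounded convex set contains a
convex combination of slices \cite[Lemma II.1]{GGMS}. So slices may be
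replaced by nonempty relatively weakly open sets in the definition of
strong regularity. In the three definitions above it makes no difference
whether the convex sets are required to be closed. A random vector is
\emph{simple} if it takes finitely many values, and $\E$ denotes
expectation.

For a finite-dimensional space $E$, let $\bc(E)$ be the least basis
constant of a basis of $E$, with $\bc(\{0\})=1$. A hyperplane of a
finite-dimensional space is $2$-complemented, so
\begin{equation}\label{line}
\bc(E+\mathbb Rv)\le 2\bc(E).
\end{equation}
We call a finite or infinite sequence $(F_t)$ of finite-dimensional
subspaces \emph{successive} if
$$\|z_1+\dots+z_t\|\le 2\|z_1+\dots+z_s\|\qquad(t\le s,\ z_i\in F_i).$$
If moreover $\bc(F_t)\le K$ for all $t$, then listing bases of the $F_t$
one after another gives a basis of their closed span with constant at most
$2+4K$. The constant is at most $2$ if $\dim F_t\le1$ for all $t$. Given a
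finite-dimensional subspace $E$, there is a closed finite-codimensional
subspace $Z$ with $\|e\|\le2\|e+z\|$ for $e\in E$, $z\in Z$. We then say
that $Z$ is \emph{far from} $E$. Thus $(F_t)$ is successive if
$F_t\subseteq Z_t$, where $(Z_t)$ decreases and $Z_{t+1}$ is far from
$F_1+\dots+F_t$.

A space has \emph{trivial type} if it has no Rademacher type $p>1$. This
property passes to closed finite-codimensional subspaces. By Pisier's
theorem \cite{Pi}, such a space contains $2$-isomorphic copies of
$\ell_1^N$ for every $N$. Finally, we use the following fact. If $X$ does
not contain $\ell_1$, then every point in the weak closure of a bounded set
$V\subseteq X$ is the weak limit of a sequence in $V$. This is proved in
\cite{BFT} for separable $X$, and the general case follows from Kaplansky's
theorem.

\section{Main results.}

All our constructions rest on the following proposition. Its point is that
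nothing is assumed about the geometry of the individual blocks, nor about
their number.

\begin{proposition}\label{marker}
Let $Z$ be a Banach space of trivial type, $\theta>0$, and let
$F_1,\dots,F_s$ be successive subspaces of $Z$. Let $S_t\subseteq F_t$ be
nonempty finite sets of vectors of norm at most $\theta$. Then there is a
finite-dimensional subspace $G\subseteq Z$ with $\bc(G)\le28$ such that
$$\dist(u,G)\le\theta\qquad\text{for every } u\in S_1+\dots+S_s.$$
\end{proposition}

\begin{proof}
Let $\mathcal T$ be the set of sequences $\beta=(y_1,\dots,y_t)$ with
$1\le t\le s$ and $y_i\in S_i$. Write $|\beta|=t$ and $y_\beta=y_t$, and let
$\beta^-$ be $\beta$ without its last term. Put $F=F_1+\dots+F_s$. In a
subspace far from $F$ choose vectors $(e_\beta)_{\beta\in\mathcal T}$ with
$$\tfrac12\sum|c_\beta|\le\Big\|\sum c_\beta e_\beta\Big\|\le\sum|c_\beta|,$$
and write $\|\sum c_\beta e_\beta\|_1=\sum|c_\beta|$. With $e_\emptyset=0$,
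define
$$b_\beta=y_\beta+\theta(e_\beta-e_{\beta^-}),\qquad
G=\spn\{b_\beta:\beta\in\mathcal T\}.$$
Adding these vectors along the initial segments of $\beta=(y_1,\dots,y_s)$
gives $y_1+\dots+y_s+\theta e_\beta\in G$. This proves the distance
estimate.

Let $u=\sum a_\beta b_\beta$, and put
$$f_t=\sum_{|\beta|\le t}a_\beta y_\beta,\qquad
h_t=\theta\sum_{|\beta|\le t}a_\beta(e_\beta-e_{\beta^-}).$$
Then $u=f_s+h_s$, so $\|f_s\|\le2\|u\|$ and
$\|h_s\|_1\le2\|h_s\|\le6\|u\|$. As the $F_t$ are successive,
$\|f_t\|\le4\|u\|$ for all $t$. Consider the linear map which sends
$e_\beta$ to $e_{\beta'}$, where $\beta'$ is the initial segment of $\beta$
of length $\min\{t,|\beta|\}$. It is a contraction for $\|\cdot\|_1$ and
sends $h_s$ to $h_t$. Hence $\|h_t\|\le\|h_t\|_1\le6\|u\|$. For $|\beta|=t$
the coefficient of $e_\beta$ in $h_t$ is $\theta a_\beta$, so
$$\theta\sum_{|\beta|=t}|a_\beta|\le6\|u\|\qquad(1\le t\le s).$$
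In particular the $b_\beta$ are linearly independent. Order them by
increasing length. A partial sum of $\sum a_\beta b_\beta$ consists of some
$f_t+h_t$ and of some terms of length $t+1$. Since
$\|b_\beta\|\le3\theta$, its norm is at most $(4+6+18)\|u\|$.
\end{proof}

We deal first with strong regularity and the CPCP, and treat both at once.
In the first case all convex combinations of nonempty relatively weakly
open subsets of a convex set will be called \emph{admissible}. In the
second case only those with a single term are admissible. Suppose that $X$
fails the property under consideration. Then there are a nonempty convex
set $C\subseteq B_X$ and $0<\delta<1$ such that all admissible combinations
in $C$ have diameter greater than $2\delta$.

An \emph{array} is a family of vectors $y=(y_{ij})$, $1\le i\le n$,
$1\le j\le s$. Given weights $\lambda_{ij}\ge0$ with
$\sum_j\lambda_{ij}=1$, we write $y_i=\sum_j\lambda_{ij}y_{ij}$. In the
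case of the CPCP we always take $n=s=1$.

\begin{lemma}\label{step}
Let $(x_{ij})$ be an array in $C$ with weights $(\lambda_{ij})$. Let
$\eps>0$, $k\in\mathbb N$, and let $Z$ be a closed finite-codimensional
subspace of $X$. Then there are a finite-dimensional subspace
$G\subseteq Z$ with $\bc(G)\le2+48/\delta$ and a finite set $S$ of arrays
$y$ with all $x_{ij}+y_{ij}\in C$, such that one of the following holds.
\begin{enumerate}
\item[(I)] Every $y\in S$ satisfies $\dist(y_i,G)\le2^{-k}$ for all $i$, and
\begin{equation}\label{l1}
\Big\|\sum_ia_iy_i\Big\|\ge\frac\delta2\sum_i|a_i|\qquad(a\in\mathbb R^n).
\end{equation}
Given $f_1,\dots,f_l\in B_{X^*}$ with $l\le k$, there is $y\in S$ with
$|f_p(y_i)|\le2nl\eps$ for all $p,i$.
\item[(II)] Every $y\in S$ satisfies $\dist(y_{ij},G)\le2^{-k}$ for all
$i,j$, and $\max_i\|y_i\|\ge\eps$. Given $f_1,\dots,f_k\in B_{X^*}$, there
is $y\in S$ with $|f_p(y_{ij})|\le2^{-k}$ for all $p,i,j$.
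\end{enumerate}
\end{lemma}

\begin{proof}
Let $V$ be the set of arrays $y$ which satisfy \eqref{l1} and have all
$x_{ij}+y_{ij}\in C$. We claim that $0$ is in the weak closure of $V$. For
$\sum|a_i|=1$, consider the set
$$O_a=\Big\{u\in C^{ns}:
\Big\|\sum_{i,j}a_i\lambda_{ij}(u_{ij}-x_{ij})\Big\|>\delta\Big\}.$$
It is relatively weakly open in $C^{ns}$. It is also weakly dense. Indeed,
if the $W_{ij}$ are nonempty and relatively weakly open in $C$, then
$\sum a_i\lambda_{ij}W_{ij}$ has the same diameter as
$\sum|a_i|\lambda_{ij}W_{ij}$, which exceeds $2\delta$. Now intersect the
$O_a$ over a finite $\delta/4$-net of the sphere of $\ell_1^n$. The
intersection is weakly dense, and $u-x\in V$ for each of its elements $u$,
because $\|u_i-x_i\|\le2$. This proves the claim.

Put $\eta=\min\{2^{-k-1},\delta/4,\eps\}$ and $Z_1=Z$. Below we choose
finite sets $V_r\subseteq V$ whose entries $y_{ij}$ are within $\eta$ of
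vectors $y'_{ij}\in Z_r$. We let $F_r$ be the span of these $y'_{ij}$, and
take $Z_{r+1}\subseteq Z_r$ far from $F_1+\dots+F_r$. Then $(F_r)$ is
successive. Note that $\dist(\cdot,Z_r)$ is weakly continuous and that
$\|y'_{ij}\|\le3$. If $y^r\in V_r$ for $r\le R$, then \eqref{l1} shows that
$\spn\{(y^r)'_i:i\le n\}$ has a basis with constant at most $12/\delta$.
Hence the sum $G$ of these spans satisfies
\begin{equation}\label{sparseG}
G\subseteq Z,\qquad\bc(G)\le2+48/\delta,\qquad\dist(y^r_i,G)\le\eta.
\end{equation}

Suppose first that $X$ does not contain $\ell_1$. Then neither does
$X^{ns}$, so $V$ contains a weakly null sequence $(y^r)$. Passing to a
subsequence, we may take $V_r=\{y^r\}$. By weak$^*$ compactness of
$(B_{X^*})^k$ there is $R$ such that, for any $f_1,\dots,f_k\in B_{X^*}$,
some $r\le R$ has $|f_p(y^r_{ij})|<\eta$ for all $p,i,j$. So (I) holds for
$S=\{y^1,\dots,y^R\}$, by \eqref{sparseG}.

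Suppose now that $X$ contains $\ell_1$, and let $R=3\cdot2^{k+1}$. By the
claim and weak$^*$ compactness we can choose $V_1,\dots,V_R$ so that, for
any $f_1,\dots,f_k\in B_{X^*}$, each $V_r$ contains an array $y$ with all
$|f_p(y_{ij})|<\eta$. There are two cases.

Assume that for some choice of $y^r\in V_r$ we have
$\|\frac1R\sum_{r\in J}y^r_i\|<\eps$ for all $i$ and all
$J\subseteq\{1,\dots,R\}$. Then $\frac1R\sum_r|f(y^r_i)|\le2\eps$ for
$f\in B_{X^*}$. Summing over $i$ and over $l$ functionals, we see that (I)
holds for $S=\{y^1,\dots,y^R\}$.

Otherwise, let $S$ be the set of arrays $y=\frac1R\sum_{r\in J}y^r$, with
$y^r\in V_r$ and $J\subseteq\{1,\dots,R\}$, which satisfy
$\max_i\|y_i\|\ge\eps$. By convexity, $x_{ij}+y_{ij}\in C$. Given $k$
functionals, choose each $y^r\in V_r$ to be $\eta$-small on them, and then
choose $J$ so that the resulting array is in $S$. This gives the last
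assertion of (II). To obtain $G$, apply Proposition \ref{marker} in $Z$,
with $\theta=2^{-k-1}$, to the sets
$S_r=\{0\}\cup\{y'_{ij}/R:y\in V_r,\ i\le n,\ j\le s\}$.
\end{proof}

\begin{theorem}\label{regular}
Let $X$ be a Banach space which is not strongly regular (respectively,
which fails the CPCP). Then $X$ has a closed subspace with a basis which
is not strongly regular (respectively, which fails the CPCP).
\end{theorem}

\begin{proof}
Fix $x_0\in C$. We construct successive subspaces $G_1,G_2,\dots$ and a
countable set of pairs $(x,\tilde x)\in C\times X$. We start with the pair
$(x_0,0)$, and after each step we close the set of pairs under rational
convex combinations. A \emph{task} consists of an array of pairs
$(x_{ij},\tilde x_{ij})$, rational weights $\lambda_{ij}$, and a rational
$\eps>0$. There are countably many tasks, so we can arrange that every task
which ever becomes available is treated at infinitely many steps.

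At step $k$ apply Lemma \ref{step} to the current task, in a subspace $Z$
which is contained in the previous ones and is far from
$G_1+\dots+G_{k-1}$. Call the resulting subspace $G_k$. In case (I), for
each $y\in S$ and each $i$, choose $\tilde y_i\in G_k$ within $2^{-k}$ of
$y_i$ and add the pair $(x_i+y_i,\tilde x_i+\tilde y_i)$. In case (II),
choose $\tilde y_{ij}\in G_k$ within $2^{-k}$ of $y_{ij}$ and add the pairs
$(x_{ij}+y_{ij},\tilde x_{ij}+\tilde y_{ij})$.

The closed span $Y$ of the $G_k$ has a basis. By induction, the pairs
present after step $k$ satisfy $\tilde x\in Y$ and
$\|x-x_0-\tilde x\|\le\sum_{j\le k}2^{-j}$. So the norm closure $H$ of the
set of all $\tilde x$ is a bounded convex subset of $Y$.

Suppose that $Y$ has the property under consideration. Then there is an
admissible combination $\sum_{i=1}^n\mu_iW_i$ in $H$ of diameter less than
$\delta/4$. Choose $u_i\in W_i$, $f_1,\dots,f_l\in B_{X^*}$ and $\eta>0$
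such that
$$\{w\in H:|f_p(w-u_i)|<3\eta\text{ for all }p\}\subseteq W_i .$$
Let $W_i'$ be the set defined in the same way with $\eta$ in place of
$3\eta$. It is convex. Fix a rational $\eps>0$ with $2nl\eps<\eta$. Applying
the hypothesis to $W_i'$, we find admissible combinations
$\sum_j\lambda_{ij}W_{ij}$ of diameter less than $\eps/2$, where
$W_{ij}\subseteq W_i'$ is relatively weakly open in $H$. We may assume that
the weights are rational and that the number of terms does not depend on
$i$. Choose pairs $(x_{ij},\tilde x_{ij})$ with $\tilde x_{ij}\in W_{ij}$.
Then $\tilde x_i\in W'_i$. These data form a task, which is treated at
arbitrarily late steps $k$.

Assume that (I) occurs for a large $k$. Then some $y\in S$ has
$|f_p(\tilde y_i)|<2\eta$ for all $p,i$. So both $\tilde x_i$ and
$\tilde x_i+\tilde y_i$ belong to $W_i$, and
$\|\sum\mu_i\tilde y_i\|<\delta/4$. But \eqref{l1} gives
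$\|\sum\mu_i\tilde y_i\|\ge\delta/2-2^{-k}$, a contradiction.

Assume that (II) occurs for a large $k$. Each $W_{ij}$ contains a basic weak
neighbourhood of $\tilde x_{ij}$ in $H$, which does not depend on $k$. So
some $y\in S$ has $\tilde x_{ij}+\tilde y_{ij}\in W_{ij}$ for all $i,j$.
Hence $\|\sum_j\lambda_{ij}\tilde y_{ij}\|<\eps/2$ for all $i$, and
$\max_i\|y_i\|<\eps/2+2^{-k}<\eps$. This is again a contradiction.
\end{proof}

A space with the SD2P is not strongly regular. So the duality in
\cite{BLR1} gives the following.

\begin{corollary}
If the norm of $X^*$ is octahedral, then $X$ has a closed subspace with a
basis which is not strongly regular.
\end{corollary}

We turn to the strongly regular case. \emph{In the next three lemmas $X$ is
a strongly regular space which fails the RNP and has an FDD.} Let $P_n$ be
the partial sum projections, with $P_0=0$, and put $Q_n=I-P_n$. After
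renorming, we assume that $\|P_n-P_m\|\le1$ for all $m<n$.

Let $\hX\supseteq X$ be the Banach space of formal series $z$ in the FDD
with $\|z\|=\sup_n\|P_nz\|<\infty$. The maps $P_n$ and $Q_n$ are
contractions on $\hX$, and the norm is lower semicontinuous for
coordinatewise convergence. Integrals of $\hX$-valued functions are taken
coordinatewise. Put
$$q(z)=\dist(z,X)=\lim_m\|Q_mz\|,$$
where the sequence on the right is nonincreasing. We say that $P_n$
\emph{norms} a subspace $E\subseteq\hX$ if $\|z\|\le2\|P_nz\|$ for $z\in E$.
If $E$ is finite-dimensional, this holds for all large $n$ by Dini's
theorem, and then $Q_n\hX$ is far from $E$.

Consider a finitely branching tree without terminal nodes. Its set of
branches $\Omega$ is a compact metric space. For a node $\sigma$ of length
$|\sigma|$, the \emph{cylinder} $[\sigma]$ is the set of branches through
$\sigma$.

\begin{lemma}\label{tree}
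There are such a tree, a map $\psi:\Omega\to B_{\hX}$ and $\delta>0$ with
the following properties.
\begin{enumerate}
\item[(i)] $P_n\psi$ is constant on $[\sigma]$ whenever $|\sigma|\ge n$.
\item[(ii)] $q(\psi(\omega))\ge\delta$ for all $\omega\in\Omega$.
\item[(iii)] For each node $\sigma$ there are an integer $m_\sigma$ and
convex weights $(\lambda_\tau)$ on the immediate successors $\tau$ of
$\sigma$ such that
$$\Big\|Q_{m_\sigma}\sum_\tau\lambda_\tau\psi(\omega_\tau)\Big\|
\le2^{-|\sigma|}\qquad\text{whenever }\omega_\tau\in[\tau].$$
\end{enumerate}
\end{lemma}

\begin{proof}
There is an operator $T:L_1[0,1]\to X$ with no Bochner density \cite{DU}.
The densities of the finite-rank operators $P_nT$ define a bounded function
$\phi:[0,1]\to\hX$ with $Tf=\int f\phi$. It does not belong to $X$ almost
everywhere, since otherwise it would be a Bochner density of $T$. Replace
the $n$-th coordinate of $\phi$ by a simple function within $2^{-n}$ of it.
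This adds a bounded measurable $X$-valued function to $\phi$, so the
integrals $Tf=\int f\phi$ remain in $X$. After scaling we have
$\|\phi\|\le1$, and $q(\phi)>\delta>0$ on a set $A_\emptyset$ of positive
measure.

For a set $A$ of positive measure let $C_A$ be the convex set of all $Tf$,
where $f$ is a probability density supported on $A$. Every nonempty
relatively weakly open subset $W$ of $C_A$ contains a convex combination of
sets $C_{A_j}$ with $A_j\subseteq A$. Indeed, let $Tf\in W$, and take
finitely many functionals $x^*$ and a tolerance which define a neighbourhood
of $Tf$ inside $W$. Split $A$, up to a null set, into finitely many sets
$A_j$ of positive measure on which all the functions $T^*x^*\in L_\infty$
oscillate by less than the tolerance. Then
$\sum_j(\int_{A_j}f)\,C_{A_j}\subseteq W$. By strong regularity it follows
that there are convex combinations $\sum_j\lambda_jC_{A_j}$, with
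$A_j\subseteq A$, of arbitrarily small diameter. If such a set has diameter
less than $\eps$, then $\|Q_mx\|\le\eps$ on it for some $m$, because it lies
in $X$.

Starting from $A_\emptyset$, we thus give each node $\sigma$ finitely many
successors $\tau$, sets $A_\tau\subseteq A_\sigma$ of positive measure and
convex weights $\lambda_\tau$ such that
\begin{equation}\label{small}
\|Q_{m_\sigma}x\|\le2^{-|\sigma|}\qquad
\Big(x\in\sum_\tau\lambda_\tau C_{A_\tau}\Big).
\end{equation}
Shrinking $A_\tau$ preserves \eqref{small}. So, before defining the
successors of $\tau$, we may arrange that for some $n>|\tau|$ the function
$P_n\phi$ is constant on $A_\tau$ and $\|Q_{|\tau|}P_n\phi\|>\delta$ there.
Along a branch $\omega$ these constant values are consistent, and they define
$\psi(\omega)\in B_{\hX}$. Properties (i) and (ii) are clear. If
$\omega\in[\tau]$, then $\psi(\omega)$ is a coordinatewise limit of points of
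$C_{A_\tau}$. So (iii) follows from \eqref{small}.
\end{proof}

The next lemma selects branches whose tails form a basic sequence, and for
which small tails survive small changes of the branches.

\begin{lemma}\label{generic}
There is a countable dense set $D\subseteq\Omega$ such that any distinct
$d_1,\dots,d_N\in D$ have the following properties.
\begin{enumerate}
\item[(i)] For all large $m$ we have
$\bc(Q_m\spn\{\psi(d_i):i\le N\})\le4$.
\item[(ii)] If $\lambda_i\in\mathbb Q$ and
$q(\sum\lambda_i\psi(d_i))<\eps$, then there are $m$ and cylinders
$U_i\ni d_i$ such that $\|Q_m\sum\lambda_i\psi(\omega_i)\|<\eps$ whenever
$\omega_i\in U_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Phi\in B_{\hX^*}$ vanish on $X$, so that $|\Phi|\le q$. We first show
that $\Phi\circ\psi=0$ on a comeager set. For a node $\tau$ let $a_\tau$ and
$b_\tau$ be the infimum and the supremum of $\Phi\circ\psi$ on $[\tau]$.
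Lemma \ref{tree}(iii), applied to long extensions of $\tau$, gives
$a_\tau\le0\le b_\tau$. Applied to $\sigma$, it gives
$\sum_\tau\lambda_\tau(b_\tau-a_\tau)\le2^{1-|\sigma|}$. Hence every
$\sigma$ has a successor on whose cylinder
$|\Phi\circ\psi|\le2^{1-|\sigma|}$. So for each $\eta>0$ the set
$\{|\Phi\circ\psi|\le\eta\}$ contains a dense open set, as required.

For $m\ge0$ and $\lambda\in\mathbb Q^N$, the function
$\|Q_m\sum\lambda_i\psi(\omega_i)\|$ is bounded and lower semicontinuous on
$\Omega^N$. So the set $M_N$ of common points of continuity of these
countably many functions is comeager. It is invariant under permutations of
the coordinates, and every tuple in $M_N$ satisfies (ii).

Call a finite sequence in $\Omega$ \emph{good} if, for each of its
subsequences $s$ (including the empty one) and each $N\ge\max\{|s|,1\}$, the
set $\{t\in\Omega^{N-|s|}:(s,t)\in M_N\}$ is comeager. For $N=|s|$ this means
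$s\in M_N$. The empty sequence is good. By the Kuratowski-Ulam theorem
\cite[Theorem 8.41]{Ke}, a good sequence remains good after appending any
point of a suitable comeager set.

Enumerate the cylinders, and choose $d^n$ in the $n$-th one by induction, as
follows. Having chosen $d^n$, take a finite set $\mathcal N_n$ of functionals
$\Phi$ as above such that $q\le2\max_{\Phi\in\mathcal N_n}|\Phi|$ on
$\spn\{\psi(d^i):i\le n\}$. Then choose $d^{n+1}$ so that
$(d^1,\dots,d^{n+1})$ is good and $\Phi(\psi(d^{n+1}))=0$ for all
$\Phi\in\mathcal N_1\cup\dots\cup\mathcal N_n$. Put $D=\{d^n:n\ge1\}$. Then
(ii) holds. The vectors $\psi(d^n)$ are nonzero modulo $X$, and they form a
basic sequence with constant at most $2$ for $q$. On the span of finitely
many of them, Dini's theorem gives $q(z)\le\|Q_mz\|\le2q(z)$ for all large
$m$. This proves (i).
\end{proof}

Call a nonempty finite set $\Gamma\subseteq D$ \emph{sparse} if
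$$\bc\big(\spn\{\psi(\gamma)-\psi(\gamma'):\gamma,\gamma'\in\Gamma\}\big)\le2 .$$
Call a pair $(U,\eps)$, where $U$ is a cylinder and $\eps>0$, an
\emph{obstruction} if $q\ge\eps$ on $\co\psi(\Gamma)$ for every sparse
$\Gamma\subseteq U$. Our last lemma shows that Proposition \ref{marker} is
available whenever there is an obstruction.

\begin{lemma}\label{type}
If there is an obstruction, then $X$ has trivial type.
\end{lemma}

\begin{proof}
Let $(U,\eps)$ be an obstruction, and suppose that $X$ has type $p>1$. Then
so does $\hX$, since $\|z\|=\lim\|P_nz\|$. Fix $d\in D\cap U$. For
$r=1,2,\dots$ choose a node $\sigma_r$ on the branch $d$, longer than the
previous ones, with $[\sigma_r]\subseteq U$ and $2^{-|\sigma_r|}<\eps/2$. We
also require that $P_{|\sigma_r|}$ norms the span of the $\psi$-images of
$d$ and of all points chosen before. Then choose a point
$d_\tau\in D\cap[\tau]$ for each successor $\tau$ of $\sigma_r$.

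Let $\gamma_r$ be independent random points, equal to $d_\tau$ with
probability $\lambda_\tau$. The lines spanned by the vectors
$\psi(\gamma_r)-\psi(d)$ are successive, so $\{d,\gamma_1,\dots,\gamma_R\}$
is always sparse. Also $q(\E\psi(\gamma_r))<\eps/2$. The type inequality for
the independent centred vectors $\psi(\gamma_r)-\E\psi(\gamma_r)$ gives
$$\eps\le\E\,q\Big(\frac1R\sum_{r=1}^R\psi(\gamma_r)\Big)
\le\frac\eps2+cR^{\frac1p-1},$$
with $c$ independent of $R$. This is false for large $R$.
\end{proof}

We can now prove the main result of the paper.

\begin{theorem}\label{rnp}
Every Banach space which fails the RNP has a closed subspace with a Schauder
basis which fails the RNP.
\end{theorem}

\begin{proof}
By Bourgain's theorem we may assume that the space $X$ has an FDD. If $X$ is
not strongly regular, Theorem \ref{regular} applies. So we assume that it is
strongly regular, and use the notation above. If there is no obstruction,
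put $b=1$, $U=\Omega$ and $c=\delta$. Otherwise fix an obstruction $(U,c)$
and put $b=2$.

\medskip\noindent\emph{Step 1: a new tree.}
Each node $\alpha$ of the new tree carries a cylinder $U_\alpha$ and a point
$d_\alpha\in D\cap U_\alpha$. Write $z_\alpha=\psi(d_\alpha)$. The root
carries $U$ and any point of $D\cap U$. The children of each node will be
divided into $b$ finite \emph{families}, each with its own convex weights.
Along with generation $k+1$ we construct an integer $m_k$ and a
finite-dimensional subspace $G_k\subseteq Q_{m_k}\hX$.

Suppose that generation $k$ is defined, and let
$L_k=\spn\{z_\alpha:|\alpha|=k\}$. By Lemma \ref{generic}(i), choose $m_k$
so that $E_k=Q_{m_k}L_k$ has $\bc(E_k)\le4$. If $k\ge1$, require also that
$m_k>m_{k-1}$ and that
\begin{equation}\label{norming}
P_{m_k}\text{ norms }G_{k-1}+Q_{m_{k-1}}L_k .
\end{equation}

Go through the pairs $(\alpha,i)$, with $|\alpha|=k$ and $1\le i\le b$, one
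at a time. For each pair choose an integer $n\ge m_k$, larger than those
chosen for all earlier pairs of all generations, such that $P_n$ norms the
span of $E_k$ and of all vectors $z_\beta$ defined so far. Choose a node
$\sigma$ of the tree of Lemma \ref{tree} with $|\sigma|\ge\max\{n,k\}$ and
$d_\alpha\in[\sigma]\subseteq U_\alpha$. We choose the $i$-th family of
children $\beta$ of $\alpha$, with weights $\lambda_\beta$ and with
$U_\beta\subseteq[\sigma]$, so that for some $m$
\begin{equation}\label{stable}
\Big\|Q_m\sum_\beta\lambda_\beta\psi(\omega_\beta)\Big\|\le2^{-k}
\qquad\text{whenever }\omega_\beta\in U_\beta .
\end{equation}
If $b=2$, we take the cylinders and weights given by Lemma \ref{tree}(iii),
and any points $d_\beta\in D\cap U_\beta$. If $b=1$, we use that
$([\sigma],2^{-k})$ is not an obstruction. There are a sparse set
$\{d_\beta\}\subseteq[\sigma]$ and rational convex weights with
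$q(\sum\lambda_\beta z_\beta)<2^{-k}$. Lemma \ref{generic}(ii) then provides
the cylinders $U_\beta$.

Let $F_{\alpha,i}$ be the span of the vectors $z_\beta-z_\alpha$, with
$\beta$ in this family. By Lemma \ref{tree}(i),
$F_{\alpha,i}\subseteq Q_n\hX$. Consequently the subspaces $F_{\alpha,i}$ of
all generations, in the order of their construction, are successive. So is
the sequence formed by $E_k$ followed by the $F_{\alpha,i}$ with
$|\alpha|=k$.

It remains to define $G_k$. If $b=1$, then $\bc(F_{\alpha,1})\le4$ by
sparseness and \eqref{line}. We put
$G_k=E_k+\sum_{|\alpha|=k}F_{\alpha,1}$, so that $\bc(G_k)\le18$. If $b=2$,
let $n'$ be the integer $n$ chosen for the first pair of this generation. By
Lemma \ref{type}, $Q_{n'}\hX$ has trivial type. Apply Proposition
\ref{marker} in this space, with $\theta=2^{-k}$, to the sets
$$S_{\alpha,i}=\{0\}\cup\{2^{-k-1}(z_\beta-z_\alpha):
\beta\text{ in the $i$-th family of }\alpha\}\qquad(|\alpha|=k).$$
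Let $G$ be the resulting subspace and put $G_k=E_k+G$. The pair $E_k,G$ is
successive, so $\bc(G_k)\le114$.

\medskip\noindent\emph{Step 2: a random series.}
Consider a random population which starts with the root. Each individual
selects, independently, one child from each of its $b$ families, according
to the weights. Let $\mathcal F_k$ be the finite $\sigma$-algebra generated
by the population up to generation $k$, and let $\mathcal F$ be the
$\sigma$-algebra generated by all the $\mathcal F_k$. Let $\xi_k$ be the
average of $z_\alpha$ over the $b^k$ individuals of generation $k$.

We claim that
\begin{equation}\label{large}
q(\xi_k)\ge c .
\end{equation}
For $b=1$ this is Lemma \ref{tree}(ii). For $b=2$, let $\Gamma\subseteq U$
consist of the points $d_\alpha$ of all individuals up to generation $k$.
The differences $z_\beta-z_\alpha$ between an individual and its parent span
all differences of elements of $\psi(\Gamma)$. They lie in distinct subspaces
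$F_{\alpha,i}$, which are successive. So $\Gamma$ is sparse, and
\eqref{large} follows because $(U,c)$ is an obstruction.

If $b=1$, then $\xi_{k+1}-\xi_k$ belongs to some $F_{\alpha,1}$ with
$|\alpha|=k$. If $b=2$, it belongs to the sum of the sets $S_{\alpha,i}$. In
both cases $P_{m_k}\xi_{k+1}=P_{m_k}\xi_k$, and since
$Q_{m_k}\xi_k\in E_k$,
$$\dist(Q_{m_k}\xi_{k+1},G_k)\le2^{-k}.$$
So $\xi_k$ converges coordinatewise to a random element $\xi$ of $B_{\hX}$.
With $\Delta_k=P_{m_{k+1}}-P_{m_k}$ we have
$\Delta_k\xi=P_{m_{k+1}}Q_{m_k}\xi_{k+1}$. Put $G_k'=P_{m_{k+1}}G_k$, a
subspace of $\Delta_kX$. By \eqref{norming} and \eqref{large},
\begin{equation}\label{blocks}
\bc(G_k')\le228,\qquad\dist(\Delta_k\xi,G'_k)\le2^{-k},\qquad
\|\Delta_k\xi\|\ge c/2 .
\end{equation}
In particular $\xi$ never belongs to $X$.

\medskip\noindent\emph{Step 3: $\E(1_A\xi)\in X$ for every
$A\in\mathcal F$.}
Fix $k$, and take $m$ such that \eqref{stable} holds for all families of all
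nodes of generation $k$. The point carried by any descendant of $\beta$ lies
in $U_\beta$. Hence, for $l>k$, every value of $\E(\xi_l|\mathcal F_k)$ is an
average of vectors $\sum_\beta\lambda_\beta w_\beta$, where $\beta$ runs
through one of these families and $w_\beta\in\co\psi(U_\beta)$. By
\eqref{stable} and convexity,
$\|Q_m\E(\xi_l|\mathcal F_k)\|\le2^{-k}$. Letting $l\to\infty$ gives
$q(\E(1_A\xi))\le2^{-k}$ for $A\in\mathcal F_k$. As the $\mathcal F_k$
increase, $\E(1_A\xi)\in X$ for $A\in\bigcup_k\mathcal F_k$. The general case
follows by approximation, since $\xi$ is bounded.

\medskip\noindent\emph{Step 4: the subspace.}
Let $Y\subseteq X$ be the closed span of the $G_k'$. These subspaces are
successive, so $Y$ has a basis by \eqref{blocks}. Choose simple random vectors
$g_k$ with values in $G_k'$ and $\|g_k-\Delta_k\xi\|\le2^{-k}$. Then
$$\zeta=-P_{m_0}\xi+\sum_{k\ge0}(g_k-\Delta_k\xi)$$
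is a bounded measurable function with values in $X$, and $\xi+\zeta$ is the
formal series $\sum_kg_k$. Put $\nu(A)=\E(1_A(\xi+\zeta))$. By Step 3,
$\nu(A)\in X$. Moreover $P_{m_0}\nu(A)=0$ and
$\Delta_k\nu(A)=\E(1_Ag_k)\in G_k'$, so $\nu(A)\in Y$. Thus $\nu$ is a
$Y$-valued measure dominated by a multiple of the underlying probability. A
Bochner density of $\nu$ would agree with $\xi+\zeta$ almost surely in every
coordinate, and then $\xi$ would belong to $X$ almost surely. This
contradicts Step 2. Therefore $Y$ fails the RNP.
\end{proof}

The Krein-Milman property passes to closed subspaces. So the classical
question whether it implies the RNP is reduced to spaces with a basis.

\begin{corollary}
If there is a Banach space with the Krein-Milman property and without the
RNP, then there is one with a Schauder basis.
\end{corollary}

Our last result is isometric. Recall from \cite{KSSW} that $X$ has the
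Daugavet property if, and only if, for every $x\in S_X$ and $\eps>0$, every
slice of $B_X$ contains a point $w$ with $\|x+w\|>2-\eps$. Such a space
contains $\ell_1$ \cite{KSSW}, and both $X$ and $X^*$ have octahedral norms
\cite{BLR1}. By \cite{Sh}, slices may be replaced here by nonempty relatively
weakly open sets. It follows that, for $u\in X$ and $\theta>0$, the set
$$O(u,\theta)=\{z\in B_X:\|u+z\|>\|u\|+1-\theta\}$$
is relatively weakly open and weakly dense in $B_X$.

\begin{theorem}\label{daugavet}
Every Banach space with the Daugavet property has a closed subspace with a
basis which has the Daugavet property.
\end{theorem}

\begin{proof}
Let $x,y\in S_X$ and $0<\theta<1$, and let $Z=Z_1$ be a closed
finite-codimensional subspace. Take an integer $R\ge3/\theta$. We choose
simple random vectors $z_1,\dots,z_R$ by induction. Consider the points $z$
which belong to $O(u,\theta)$ for each of the finitely many values $u$ of
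$Rx+z_1+\dots+z_{r-1}$, and which satisfy $\dist(z-y,Z_r)<\theta$. The point
$y$ is in the weak closure of this set. By Mazur's theorem there is a simple
$z_r$ with values in the set and $\|\E z_r-y\|<\theta$. Approximate the values
of $z_r-y$ within $\theta$ by vectors of $Z_r$. Let $F_r$ be the span of these
vectors, and take $Z_{r+1}\subseteq Z_r$ far from $F_1+\dots+F_r$.

Put $w=\frac1R\sum_rz_r\in B_X$. Apply Proposition \ref{marker} to the
approximating vectors divided by $R$. We get $G\subseteq Z$ with
$\bc(G)\le28$ and
\begin{equation}\label{dstep}
\|x+w\|>2-\theta,\qquad\|\E w-y\|<\theta,\qquad\dist(w-y,G)\le2\theta .
\end{equation}

Starting with any line $G_0$, construct successive subspaces $G_k$ in this
way. At step $k$ use $\theta=2^{-k}$ and a pair $(x,y)$ of unit vectors of
$G_0+\dots+G_{k-1}$. Arrange that every pair of points of some dense subset of
$S_Y$ is used infinitely often, where $Y$ is the closed span of the $G_k$.
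Then $Y$ has a basis.

Let $f\in S_{X^*}$ extend a norm-one functional which defines a slice of
$B_Y$. Take $x$ and $y$ in the dense set, with $y$ in the slice. By
\eqref{dstep}, for arbitrarily small $\theta$ some value of $w$ satisfies
$f(w)>f(y)-\theta$ and is within $4\theta$ of a point $\tilde w\in B_Y$. For
small $\theta$ the point $\tilde w$ lies in the slice, and
$\|x+\tilde w\|>2-5\theta$. So $Y$ has the Daugavet property.
\end{proof}

The proof of Theorem \ref{regular} uses convexity in an essential way, since
it replaces points by averages. We do not know whether the point of continuity
property, which concerns arbitrary closed bounded sets, is also determined by
subspaces with a basis. Nor do we know whether the SD2P can replace the
Daugavet property in Theorem \ref{daugavet}.

\end{document}
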